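\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\M}{\mathbf{M}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\On}{\mathbf{On}}
\DeclareMathOperator{\cof}{\mathsf{cf}}
\newcommand{\rng}{\mathrm{rng}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\rst}{\restriction}
\newcommand{\pw}{\mathcal{P}}
\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\PFA}{\mathsf{PFA}}
\newcommand{\BPFA}{\mathsf{BPFA}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\newtheorem{conjecture}[lemma]{Conjecture}

\begin{document}

\title[Cardinal correct inner models]{Covering and downward transference for cardinal correct inner models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
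If there is a proper class of strongly compact cardinals, then every inner
model $\M$ with the same cardinals as $\V$ has the $\kappa$-cover property for
every strongly compact $\kappa$. If Martin's maximum also holds, then $\M$
contains every $\omega_1$-sequence of ordinals. This proves the conjecture of
Caicedo and Veli\v ckovi\'c granting large cardinals. When $\V$ is a set generic
extension of $\M$, we prove the conjecture outright.

Under the same large cardinal hypothesis, every inner model with the same
cofinalities as $\V$ is $\Sigma^1_3$-correct and contains $M_1^\sharp$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation}

How much of the universe must an inner model contain if it agrees with the
universe about cardinals? Caicedo-Zeman \cite{CZ} showed that an inner model
$\M$ with $\omega_2^{\M}=\omega_2$ contains all sound mice up to $0^\P$ that
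project to $\omega$. They also derived $\Sigma^1_3$-correctness from agreement
of cardinals, under hypotheses that rule out inner models with Woodin cardinals.
At a Woodin cardinal the picture was unclear. They observe that if the proper
forcing axiom $\PFA$ holds and $\M$ has {\em all} the cardinals right, then $\M$
believes that $M_1^\sharp$ exists, and they leave open whether it has the true
$M_1^\sharp$.

Their work grew out of two theorems on forcing axioms. Suppose that
$\omega_2^{\M}=\omega_2$. Then $\pw(\omega_1)\subseteq\M$ if Martin's maximum
$\MM$ holds in $\V$, by Veli\v ckovi\'c \cite{Ve}, and also if the bounded proper
forcing axiom $\BPFA$ holds in both models, by Caicedo-Veli\v ckovi\'c
\cite{CV}. The central problem of the subject is whether these theorems have a
global form; see Viale \cite[Conjecture 1]{Vi} and Goldberg-Thei
\cite[\S2]{GT}.

\begin{conjecture}[Caicedo-Veli\v ckovi\'c]\label{conj}
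If $\M\subseteq\V$ are models of $\MM$ with the same cardinals, then they have
the same $\omega_1$-sequences of ordinals.
\end{conjecture}

The closest earlier results are in Viale \cite{Vi}. He showed that in this
situation the two models have the same ordinals of cofinality $\omega$, and the
same ordinals of cofinality $\omega_1$ if all limit cardinals are strong limits.
This excludes Prikry sequences. It does not exclude new sequences through
cardinals that are already singular in $\M$. For those one needs a covering
lemma, for a model about which nothing is known except its cardinals. Goldberg
\cite{G2} proved a covering lemma above a strongly compact cardinal for inner
models to which the $\omega$-club filters of $\V$ are amenable. We prove one that
assumes nothing about the stationary sets of the inner model.

\subsection{Main result}

Inner models are transitive proper class models of $\zfc$, and may be used as
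predicates in the axioms of $\V$.

\begin{definition}
An inner model $\M$ is {\bf cardinal correct} if it has the same cardinals as
$\V$. It has the {\bf $\rho$-cover property} if every set of ordinals of size
less than $\rho$ is contained in a member of $\M$ of size less than $\rho$.
\end{definition}

\begin{theorem}\label{main}
Let $\M$ be a cardinal correct inner model.
\begin{itemize}
\item[(a)] Suppose that there is a proper class of strongly compact cardinals.
Then $\M$ has the $\kappa$-cover property for every strongly compact $\kappa$.
\item[(b)] Suppose that $\M$ has the $\chi$-cover property for some uncountable
cardinal $\chi$. If $\MM$ holds, then $\M$ has the $\omega_1$-cover and
$\omega_2$-cover properties. The same is true under $\PFA$, provided that every
ordinal of cofinality $\omega_1$ has cofinality $\omega_1$ in $\M$.
\end{itemize}
\end{theorem}

The proof is given in Section~\ref{sect:cov}. Unlike the results of \cite{CZ},
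\cite{Ve} and \cite{CV}, it uses agreement of cardinals far above the sets being
covered. Section~\ref{sect:dis} explains why some such feature is to be
expected.

\subsection{Applications}

The first application is to Conjecture~\ref{conj}. We do not prove the
conjecture with no side hypothesis at all, but either of two natural ones
suffices. Under $\MM$ we need no forcing axiom in $\M$.

\begin{corollary}\label{cor:cv}
Let $\M$ be cardinal correct. Assume that there is a proper class of strongly
compact cardinals, or that $\V$ is a set generic extension of $\M$. Then $\M$
contains every $\omega_1$-sequence of ordinals in each of the following cases:
\begin{itemize}
\item[(a)] $\MM$ holds.
\item[(b)] $\PFA$ holds, $\M\models\BPFA$, and $\M$ and $\V$ have the same
ordinals of cofinality $\omega_1$.
\end{itemize}
\end{corollary}

\begin{proof}
The model $\M$ has the $\chi$-cover property for some uncountable $\chi$, by
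Theorem~\ref{main}(a) or by the chain condition of the forcing. By
Theorem~\ref{main}(b), the range of any $f:\omega_1\to\On$ lies inside the range
of an injection $g:\omega_1\to\On$ that belongs to $\M$. Since
$\pw(\omega_1)\subseteq\M$ by \cite{Ve} or \cite{CV}, we have
$g^{-1}\circ f\in\M$. Hence $f\in\M$.
\end{proof}

The second application concerns the transference of mice. No forcing axiom and
no anti-large cardinal hypothesis is involved.

\begin{corollary}\label{cor:mice}
Assume that there is a proper class of strongly compact cardinals, and let
$\kappa$ be the least one. Let $\M$ be an inner model with the same cofinalities
as $\V$. Then:
\begin{itemize}
\item[(a)] Every set of ordinals of size at least $\kappa$ is contained in a
member of $\M$ of the same size.
\item[(b)] $\M$ is $\Sigma^1_3$-correct, and $M_1^\sharp\in\M$.
\end{itemize}
\end{corollary}

\begin{proof}
The model $\M$ is cardinal correct. By Theorem~\ref{main}(a) and
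Lemma~\ref{silver} below, it has the $\rho$-cover property for every regular
$\rho\ge\kappa$. This gives (a), and $\Sigma^1_3$-correctness follows from
Theorem~\ref{sigma13}. If $\nu>\kappa$ is a singular strong limit cardinal, then
$\square_\nu$ fails in $\V$, and so in $\M$. As in \cite[\S1.1]{CZ}, it follows
from Steel \cite{St2} that $\M$ believes that $M_1^\sharp$ exists. Since
$M_1^\sharp$ is a $\Pi^1_3$ singleton (Steel \cite{St1}), the version in $\M$ is
the true one.
\end{proof}

\subsection{Sources}

Lemma~\ref{sc} is essentially due to Viale \cite{Vi}. Lemma~\ref{pfa} adapts his
use of mapping reflection, and he proved Lemma~\ref{mm} for strong limit
cardinals. Lemma~\ref{silver} is a variant of the covering theorem of Magidor
\cite{Ma}; see also \cite{BCGHP}. The use of large strongly compact cardinals in
Lemma~\ref{key} was suggested by Goldberg \cite{G1}, where a proper class of
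them is used, through an observation of Woodin on ultrapowers, to show that $\V$
has no nontrivial elementary embedding into a cardinal correct inner model. In
our setting there is no embedding of $\V$ to start from. The proof of
Theorem~\ref{sigma13} builds on Martin-Solovay \cite{MS}.

\section{Covered sets and background combinatorics}\label{sect:back}

From now on $\M$ is a cardinal correct inner model. A member of $\M$ has the
same cardinality in $\M$ as in $\V$. The $\alpha$-th successor
$\lambda^{+\alpha}$ of a cardinal $\lambda$ is also the same in both models. Note
that an $\M$-regular cardinal can be singular in $\V$ only if it is a limit
cardinal. Since $\M$ satisfies choice, its cover properties apply to arbitrary
subsets of $\M$.

In this section $\kappa$ is an uncountable regular cardinal such that
\begin{equation}\label{e.arith}
\theta^{<\kappa}=\theta\mbox{ for every regular }\theta>\kappa.
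\end{equation}
This holds if $\kappa$ is strongly compact, by Solovay \cite{So}. It also holds
for $\kappa=\omega_1$ under $\PFA$, which implies
$2^\omega=2^{\omega_1}=\omega_2$ and the singular cardinals hypothesis; see
\cite{Ve} and \cite{Vi}. We call a set {\em small} if it has size less than
$\kappa$. By (\ref{e.arith}), for each cardinal $\sigma\ge\kappa$,
\begin{equation}\label{e.list}
\mbox{$\M$ can list its small subsets of $\sigma$ in a sequence of length
$\sigma^+$.}
\end{equation}

\begin{definition}
A set $A\subseteq\M$ is {\bf covered} if each countable subset of $A$ is
contained in a small member of $\M$.
\end{definition}

The set $A$ need not belong to $\M$. Finite unions and finite products of
covered sets are covered. So are their images under functions in $\M$, and their
closures under countable families of functions that belong to $\M$.

Our first lemma says that a covered set that contains enough of its limit points
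forces covering outright. The idea is to code a sequence of ordinals by a
sequence of cofinalities. Below, $\lambda\cdot\omega$ and $\lambda\cdot n$ are
ordinal products.

\begin{lemma}\label{code}
Let $\lambda\ge\kappa$ be a cardinal, and let
$\Lambda=\lambda^{+\lambda\cdot\omega}$. Suppose that $A\subseteq\On$ is covered,
and that for every regular $\xi\in(\lambda,\Lambda)$ there is $\alpha\in A$ with
$\cof(\alpha)=\xi$ and $\sup(A\cap\alpha)=\alpha$. Then $\lambda$ is covered.
\end{lemma}

\begin{proof}
Let $x:\omega\to\lambda$. Put
\[
\xi_n=\lambda^{+(\lambda\cdot n+x(n)+1)},
\]
pick $\alpha_n\in A$ as in the hypothesis for $\xi_n$, and let
$\tau_n=\cof^{\M}(\alpha_n)$. The set $\{\tau_n\mid n<\omega\}$ is contained in a
small member of $\M$, and there is a function in $\M$ that sends each $\xi_n$ to
$x(n)$. So it suffices to show that $\tau_n=\xi_n$ for all but finitely many
$n$.

We have $\cof(\tau_n)=\xi_n$, so the $\tau_n$ are distinct. The limit cardinals
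in $(\lambda,\Lambda]$ are singular in $\M$. Hence if $\tau_n\le\Lambda$, then
$\tau_n$ is a successor cardinal and $\tau_n=\xi_n$. Suppose then that
$\tau_n>\Lambda$ for infinitely many $n$. Passing to a subsequence, assume that
$\Lambda<\tau_0<\tau_1<\cdots$, and let $\sigma=\sup_n\tau_n$.

In $\M$, choose increasing cofinal maps $c_\alpha:\cof^{\M}(\alpha)\to\alpha$ for
all limit $\alpha\le\sup A$. In $\V$, choose cofinal sets
$A_n\subseteq A\cap\alpha_n$ of size $\xi_n$. For $u\in\prod_nA_n$ define
$g_u\in\prod_n\tau_n$ by
\[
g_u(n)=\min\{\beta\mid c_{\alpha_n}(\beta)\ge u(n)\}.
\]
Since $A\times A$ is covered, each $\rng(g_u)$ is contained in a small subset of
$\sigma$ that lies in $\M$. There are at most
$\Lambda^\omega\le\Lambda^+\le\sigma$ functions $u$. So a proper initial segment
of the list in (\ref{e.list}) provides such sets for all $u$. That is, there is
a sequence $\langle b_\beta\mid\beta<\sigma\rangle\in\M$ of small sets such that
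every $\rng(g_u)$ is contained in some $b_\beta$. For $n\ge1$ let
\[
h(n)=\sup\Big(\tau_n\cap\bigcup_{\beta<\tau_{n-1}}b_\beta\Big).
\]
Then $h(n)<\tau_n$, because $\tau_n$ is regular in $\M$. Every $u$ satisfies
$g_u(n)\le h(n)$ for all large $n$. But we can choose $u$ with
$u(n)>c_{\alpha_n}(h(n))$ for all $n\ge1$, a contradiction.
\end{proof}

Next we pass from countable sets to larger ones. We use the following theorem of
Shelah; see Abraham-Magidor \cite[Theorem 2.15 and Lemma 2.19]{AM}.

\begin{fact}\label{eub}
Let $I$ be a proper ideal on a set $S$, and let $\eta,\theta$ be regular with
$|S|<\eta$ and $\eta^{++}<\theta$. Let $\langle g_\zeta\mid\zeta<\theta\rangle$
be a $<_I$-increasing sequence of ordinal valued functions on $S$. Suppose that
each $\zeta<\theta$ of cofinality $\eta^{++}$ has a club subset $E$ with
$\sup_{\zeta'\in E}g_{\zeta'}<_Ig_\zeta$. Then the sequence has an exact, and
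hence least, upper bound $h$ modulo $I$, and
$\{s\in S\mid\cof(h(s))<\eta\}\in I$.
\end{fact}

\begin{lemma}\label{silver}
Suppose that every ordinal is covered. Let $\rho\ge\kappa$ be regular, and
suppose that every ordinal of cofinality less than $\rho$ has cofinality less
than $\rho$ in $\M$. Then $\M$ has the $\rho$-cover property.
\end{lemma}

\begin{proof}
We show by induction on cardinals $\lambda\ge\rho$ that some family in $\M$ of
size at most $\lambda^+$ is cofinal in $([\lambda]^{<\rho},\subseteq)$. For
$z\in\M$ with $|z|<\lambda$, let $\M$ choose a family $P(z)$ of least size that
it believes to be cofinal in $[z]^{<\rho}$. By the induction hypothesis, $P(z)$
is really cofinal and has size at most $\lambda$. Let
$\langle a_\beta\mid\beta<\lambda\rangle\in\M$ enumerate
$\bigcup_{\alpha<\lambda}P(\alpha)$. If $\cof(\lambda)\ge\rho$ we are done. So
assume that $\sigma=\cof(\lambda)<\rho$. Then $\cof^{\M}(\lambda)<\rho<\lambda$.

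It is enough to find a family $Q\subseteq[\lambda]^{<\lambda}$ in $\M$, of size
at most $\lambda^+$, such that
\begin{equation}\label{e.q}
\mbox{for each $y:\sigma\to\lambda$ there is $b\in Q$ with $y^{-1}[b]$ unbounded
in $\sigma$.}
\end{equation}
Indeed, given $x\in[\lambda]^{<\rho}$, take an increasing sequence
$\langle\nu_\xi\mid\xi<\sigma\rangle$ cofinal in $\lambda$ and choose $y$ with
$x\cap\nu_\xi\subseteq a_{y(\xi)}$. For $b$ as in (\ref{e.q}), $x$ is contained
in $z_b=\bigcup_{\beta\in b}a_\beta$, which has size less than $\lambda$. So
$\bigcup_{b\in Q}P(z_b)$ is as required.

If $\sigma=\omega$, let $Q$ consist of the small subsets of $\lambda$ in $\M$.
Suppose that $\sigma>\omega$, and make the following choices in $\M$. Let
$D\subseteq\lambda$ be a club of size less than $\rho$ consisting of cardinals
above $\rho$. For $\nu\in D$ let $\langle s^\nu_\gamma\mid\gamma<\nu^+\rangle$
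list the small subsets of $\nu$. The product $\prod_{\nu\in D}\nu^+$ is
$\lambda^+$-directed modulo bounded sets, and every $\zeta<\lambda^+$ has
cofinality less than $\lambda$. So there is a sequence
$\langle g_\zeta\mid\zeta<\lambda^+\rangle$ in this product, increasing modulo
bounded sets, such that each limit $\zeta$ has a club subset $E$ with
$\sup_{\zeta'\in E}g_{\zeta'}(\nu)<g_\zeta(\nu)$ for all large $\nu$. Fix
injections $e_{\zeta,\nu}:g_\zeta(\nu)\to\nu$. Let $Q$ consist of the sets
\[
b(\zeta,\beta)=\bigcup\{s^\nu_\gamma\mid\nu\in D,\ \gamma<g_\zeta(\nu),\
e_{\zeta,\nu}(\gamma)<\beta\}\qquad(\zeta<\lambda^+,\ \beta<\lambda).
\]

We verify (\ref{e.q}) in $\V$. Let $\langle\nu_\xi\mid\xi<\sigma\rangle$ be
increasing, continuous and cofinal in $D$. Given $y$, let $S$ be the stationary
set of $\xi<\sigma$ of cofinality $\omega$ with $y[\xi]\subseteq\nu_\xi$. For
$\xi\in S$, since $\nu_\xi$ is covered, there is $f(\xi)<\nu_\xi^+$ such that
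$y^{-1}[s^{\nu_\xi}_{f(\xi)}]$ contains a cofinal subset of $\xi$.

There is $\zeta$ such that $f(\xi)<g_\zeta(\nu_\xi)$ for stationarily many
$\xi\in S$. Otherwise, $f$ is an upper bound of the functions
$\xi\mapsto g_\zeta(\nu_\xi)$ modulo the nonstationary ideal on $S$. Let $h$ be
their least upper bound, given by Fact~\ref{eub}. For almost all $\xi\in S$ we
have $h(\xi)<\nu_\xi^+$, and so $\cof(h(\xi))<\nu_\xi$, as $\nu_\xi$ is singular.
By Fodor's lemma, $\cof(h(\xi))$ is bounded below $\lambda$ on a stationary set.
This contradicts Fact~\ref{eub} for large $\eta<\lambda$.

Fix such a $\zeta$. By Fodor's lemma again, there is $\beta<\lambda$ with
$e_{\zeta,\nu_\xi}(f(\xi))<\beta$ for stationarily many $\xi$. Then
$y^{-1}[b(\zeta,\beta)]$ is unbounded in $\sigma$.
\end{proof}

\section{Covering}\label{sect:cov}

\subsection{Outline}

Both parts of Theorem~\ref{main} are proved in two steps.
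\begin{itemize}
\item[(A)] Using strong compactness or a forcing axiom, we find covered sets of
arbitrarily large size.
\item[(B)] We enlarge such a set to a covered set that contains enough of its
limit points, and apply Lemmas~\ref{code} and~\ref{silver}.
\end{itemize}
The main point is step (B) for part (a). There we show that a sufficiently large
elementary substructure of a level of $\M$ must contain a club, because omitting
a single suitable limit point would leave $\M$ with too few sets to compute a
double successor correctly.

\subsection{Part (A)}

For an ultrapower embedding $j$ of $\V$, we write $j(\M)$ for
$\bigcup_\alpha j(\M\cap V_\alpha)$.

\begin{lemma}\label{sc}
Let $\kappa$ be strongly compact.
\begin{itemize}
\item[(a)] Every ordinal of cofinality less than $\kappa$ has cofinality less
than $\kappa$ in $\M$.
\item[(b)] Every regular $\theta>\kappa$ has an unbounded covered subset.
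\end{itemize}
\end{lemma}

\begin{proof}
Given a regular $\theta>\kappa$, let $j$ be the ultrapower embedding by a fine
$\kappa$-complete ultrafilter on $[\theta]^{<\kappa}$, and let
$\zeta=\sup j[\theta]$. In the ultrapower $\cof(\zeta)<j(\kappa)$. In particular
$\zeta<j(\theta)$.

(a) Otherwise there is an $\M$-regular $\tau>\kappa$ with $\cof(\tau)<\kappa$.
Take $\theta=\tau^+$, and let $e:\zeta\to j(\tau)$ be an injection in $j(\M)$.
Since $j(\tau)=\sup j[\tau]$, there is $\beta<\tau$ such that
$A=\{\gamma<\theta\mid e(j(\gamma))<j(\beta)\}$ is unbounded. Pick
$\gamma<\theta$ with $|A\cap\gamma|=\tau$, and an injection $e':\gamma\to\tau$ in
$\M$. The image of $e^{-1}[j(\beta)]\cap j(\gamma)$ under $j(e')$ contains
$j[e'[A\cap\gamma]]$, so it is cofinal in $j(\tau)$. But it belongs to $j(\M)$
and has size less than $j(\tau)$ there, while $j(\tau)$ is regular in $j(\M)$.

(b) By (a) and elementarity, $j(\M)$ contains a club $c\subseteq\zeta$ of order
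type less than $j(\kappa)$. The set $A=j^{-1}[c]$ is unbounded in $\theta$,
because $j$ is continuous at ordinals of cofinality $\omega$. If $x\subseteq A$
is countable, then $j(x)=j[x]\subseteq c$. By elementarity, $x$ is contained in
a small member of $\M$.
\end{proof}

For forcing axioms we use two reflection principles. Let $\theta\ge\omega_2$ be
regular, and let $\Theta$ be a much larger regular cardinal. A set
$\Sigma\subseteq[\theta]^\omega$ is {\em open} if each $Z\in\Sigma$ has a finite
subset $s$ such that every infinite $Z'$ with $s\subseteq Z'\subseteq Z$ is in
$\Sigma$. It is {\em $N$-stationary} if it meets $E\cap N$ for every club
$E\subseteq[\theta]^\omega$ in $N$. A set $\mathcal S\subseteq[H_\Theta]^\omega$
is {\em projective stationary} if $\{N\in\mathcal S\mid N\cap\omega_1\in T\}$ is
stationary for every stationary $T\subseteq\omega_1$.

\begin{fact}\label{refl}\
\begin{itemize}
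\item[(a)] {\rm(Moore \cite{Mo})} Assume $\PFA$. Suppose that
$\Sigma(N)\subseteq[\theta]^\omega$ is open and $N$-stationary for all $N$ in a
club of countable elementary substructures of $H_\Theta$. Then this club
contains a continuous $\in$-chain $\langle N_\xi\mid\xi<\omega_1\rangle$ such
that, for each limit $\xi$, $N_{\xi'}\cap\theta\in\Sigma(N_\xi)$ for all large
$\xi'<\xi$.
\item[(b)] {\rm(Feng-Jech \cite{FJ})} Assume $\MM$. Then every projective
stationary subset of $[H_\Theta]^\omega$ contains a continuous $\in$-chain of
elementary substructures of length $\omega_1$.
\end{itemize}
\end{fact}

\begin{lemma}\label{pfa}
Assume $\PFA$, and let $\kappa=\omega_1$. Suppose that every ordinal of
cofinality $\omega_1$ has cofinality $\omega_1$ in $\M$. Then every regular
$\theta\ge\omega_2$ has an unbounded covered subset.
\end{lemma}

\begin{proof}
We first show the following, by induction on $|b|$.
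\begin{equation}\label{e.traces}
\parbox{4.2in}{If $b\in\M$ and $x$ is countable, then there are countable sets
$F_n\in\M$, $n<\omega$, such that for every countable $a\subseteq b$ in $\M$, the
set $a\cap x$ is contained in some $F_n$.}
\end{equation}
We may assume that $b$ is an uncountable cardinal $\sigma$ and that
$x\subseteq\sigma$. If $\cof(\sigma)>\omega$, then $x$ is bounded and the
induction hypothesis applies. Otherwise let $\sigma=\sup_k\sigma_k$ with
$\sigma_k<\sigma$. There are at most $2^\omega<\sigma^+$ traces $a\cap x$. So by
(\ref{e.list}) they are all realized by the terms of a sequence
$\langle a_\beta\mid\beta<\sigma\rangle\in\M$ of countable sets. Apply the
induction hypothesis to each of the sets $\bigcup_{\beta<\sigma_k}a_\beta$. This
proves (\ref{e.traces}).

Suppose that $\theta$ has no unbounded covered subset. Let $N\prec H_\Theta$ be
countable, with $\theta$ and $[\theta]^\omega\cap\M$ in $N$. Take sets $F^N_n$ as
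in (\ref{e.traces}) for $b=\theta$ and $x=N\cap\theta$. We may assume that they
are closed sets of ordinals and increase with $n$. Let $L_N$ be a cofinal subset
of $N\cap\omega_1$ of order type $\omega$. Let $\Sigma(N)$ be the set of
$Z\in[\theta]^\omega$ such that $\sup(Z\cap\omega_1)<N\cap\omega_1$ and
\[
\sup Z\notin F^N_{n(Z)},\quad\mbox{where }n(Z)=|L_N\cap\sup(Z\cap\omega_1)|.
\]

The set $\Sigma(N)$ is open. For if $Z\in\Sigma(N)$, there is $\beta\in Z$ such
that $[\beta,\sup Z]$ is disjoint from $F^N_{n(Z)}$. If
$\beta\in Z'\subseteq Z$, then $n(Z')\le n(Z)$, so $Z'\in\Sigma(N)$.

It is also $N$-stationary. Given a club $E\in N$, there is
$\alpha\in N\cap\omega_1$ such that
\[
A=\{\sup Z\mid Z\in E\mbox{ and }\sup(Z\cap\omega_1)=\alpha\}
\]
is unbounded in $\theta$. As $A\in N$ is not covered, some countable
$x\subseteq A$ in $N$ is contained in no countable member of $\M$. Pick
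$\gamma\in x\setminus F^N_{|L_N\cap\alpha|}$. Any $Z\in E\cap N$ witnessing that
$\gamma\in A$ belongs to $\Sigma(N)$.

Let $\langle N_\xi\mid\xi<\omega_1\rangle$ be given by Fact~\ref{refl}(a). Put
$\zeta_\xi=\sup(N_\xi\cap\theta)$ and $\zeta=\sup_\xi\zeta_\xi$. By hypothesis
there is a club $c\subseteq\zeta$ in $\M$ of order type $\omega_1$. Take a limit
$\xi$ such that $\zeta_{\xi'}\in c$ for cofinally many $\xi'<\xi$. Since
$c\cap\zeta_\xi$ is a countable member of $\M$, we have
$c\cap N_\xi\subseteq F^{N_\xi}_n$ for all large $n$. Now
$\zeta_{\xi'}\in N_\xi$ for $\xi'<\xi$, and $|L_{N_\xi}\cap N_{\xi'}|$ tends to
infinity as $\xi'$ tends to $\xi$. So $N_{\xi'}\cap\theta\notin\Sigma(N_\xi)$ for
cofinally many $\xi'<\xi$, a contradiction.
\end{proof}

Under $\MM$, the hypothesis on cofinalities in Lemma~\ref{pfa} is automatic.

\begin{lemma}\label{mm}
Assume $\MM$. Then every ordinal of cofinality $\omega_1$ has cofinality
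$\omega_1$ in $\M$.
\end{lemma}

\begin{proof}
Otherwise there is an $\M$-regular $\tau>\omega_1$ of cofinality $\omega_1$. Then
$\tau$ is a singular cardinal, and $\theta=\tau^+>2^{\omega_1}$. Let $S$ be the
set of $\gamma<\theta$ of cofinality $\omega$. We need a known consequence of
$\MM$, whose proof uses a game of the kind found in \cite{Ve}.
\begin{equation}\label{e.diag}
\parbox{4.2in}{If $S_\xi\subseteq S$ is stationary for each $\xi<\omega_1$, then
there is an increasing continuous sequence
$\langle\zeta_\xi\mid\xi<\omega_1\rangle$ in $\theta$ with $\zeta_\xi\in S_\xi$
for club many $\xi$.}
\end{equation}
By Fact~\ref{refl}(b), it suffices to see that the set of $N$ with
$\sup(N\cap\theta)\in S_{N\cap\omega_1}$ is projective stationary. Let
$T\subseteq\omega_1$ be stationary, and let $\mathrm{cl}$ denote closure under a
given countable family of functions on $H_\Theta$. For $\delta\in T$ consider the
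game of length $\omega$ in which I plays $\alpha_n<\theta$, II answers with
$\beta_n\in(\alpha_n,\theta)$, and II wins if
$N=\mathrm{cl}(\delta\cup\{\beta_n\mid n<\omega\})$ meets $\omega_1$ in $\delta$.
The game is closed for II, hence determined. If I had a winning strategy for each
$\delta\in T$, then a single sequence $\langle\beta_n\mid n<\omega\rangle$ would
be a legal reply to all these strategies. This is absurd, since the sequence wins
for club many $\delta$. So II has a winning strategy for some $\delta\in T$. Take
$\gamma\in S_\delta$ above $\omega_1$, closed under this strategy, with
$\mathrm{cl}(\gamma)\cap\theta=\gamma$. If I plays a sequence cofinal in $\gamma$,
the resulting $N$ has $N\cap\omega_1=\delta$ and $\sup(N\cap\theta)=\gamma$. This
proves (\ref{e.diag}).

In $\M$ fix injections $e_\gamma:\gamma\to\tau$ for $\gamma<\theta$, and
increasing continuous cofinal maps $c_\zeta:\cof^{\M}(\zeta)\to\zeta$ for limit
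$\zeta<\theta$. As in Ulam's argument, there is $\beta<\tau$ such that the set
$W$ of those $\alpha$ for which $\{\gamma\in S\mid e_\gamma(\alpha)=\beta\}$ is
stationary in $\V$ is unbounded in $\theta$. Fix $\alpha^*<\theta$ with
$|W\cap\alpha^*|=\tau$. Define $g:\theta\to\tau$ in $\M$ by
$g(\gamma)=e_{\alpha^*}(e_\gamma^{-1}(\beta))$ when this makes sense, and
$g(\gamma)=0$ otherwise. Then $g$ takes each of $\tau$ many values on a
stationary subset of $S$.

Let $d:\omega_1\to\tau$ be increasing, continuous and cofinal. For each
increasing $h:\omega_1\to\omega_1$, apply (\ref{e.diag}) to the sets
$S_\xi=\{\gamma\in S\mid g(\gamma)>d(h(\xi))\}$, and let $\zeta(h)$ be the
supremum of the resulting sequence. Club many $\zeta_\xi$ lie in
$\rng(c_{\zeta(h)})$, so $g\circ c_{\zeta(h)}$ is unbounded in $\tau$. Therefore
$\cof^{\M}(\zeta(h))=\tau$, and $\zeta_\xi=c_{\zeta(h)}(d(\xi))$ for club many
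$\xi$. Thus
\begin{equation}\label{e.dom}
g(c_{\zeta(h)}(d(\xi)))>d(h(\xi))\mbox{ for club many }\xi.
\end{equation}
Since $2^{\omega_1}<\theta$, all the $\zeta(h)$ lie below some $\zeta^*<\theta$.
In $\M$, where $\tau$ is regular, there is $G:\tau\to\tau$ that eventually
dominates $g\circ c_\zeta$ for every $\zeta<\zeta^*$ with
$\cof^{\M}(\zeta)=\tau$. Choosing $h$ so that $d(h(\xi))\ge G(d(\xi))$ for all
$\xi$ contradicts (\ref{e.dom}).
\end{proof}

\subsection{Proof of Theorem \ref{main}(a)}

In the next lemma $Y$ is an arbitrary set in $\V$. It is not assumed to be
covered.

\begin{lemma}\label{key}
Let $\mu$ be a singular limit of strongly compact cardinals with
$\cof(\mu)>\omega$, and let $H=H_\Theta^{\M}$ for a regular
$\Theta>2^{\mu^+}$. Suppose that $Y\prec H$, $\mu\in Y$, and $Y\cap\mu^+$ is
unbounded in $\mu^+$. Then $Y$ contains a club subset of $\mu$.
\end{lemma}

\begin{proof}
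By Lemma~\ref{sc}(a), $\tau=\cof^{\M}(\mu)<\mu$. Let $m:\tau\to\mu$ be an
increasing continuous cofinal map in $Y$. There is $\gamma\in Y\cap\mu^+$ with
$|Y\cap\gamma|=\mu$, and $Y$ contains an injection of $\gamma$ into $\mu$. So
$Y\cap\mu$ is unbounded in $\mu$. Also $|Y\cap\pw(\mu)|\ge\mu^+$, since $Y$
contains an injection of $\mu^+$ into $\pw(\mu)$.

Let $C\subseteq\mu$ be a club of order type $\cof(\mu)$ such that each $\nu\in C$
is above $\tau$, and is a limit point of $\rng(m)$, of $Y\cap\mu$, and of the
strongly compact cardinals. Each $\nu\in C$ is a singular strong limit cardinal,
and $2^\nu=\nu^+$ by \cite{So}.

We claim that, for club many $\nu\in C$,
\begin{equation}\label{e.many}
|\{b\cap\nu\mid b\in Y\cap\pw(\mu)\}|=\nu^+.
\end{equation}
This is Silver's counting argument. Suppose that (\ref{e.many}) fails on a
stationary $S\subseteq C$, and for $\nu\in S$ enumerate the sets $b\cap\nu$ in
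length $\nu$. For $b\in Y\cap\pw(\mu)$ let $g_b(\nu)<\nu$ be an index of
$b\cap\nu$. By Fodor's lemma, $g_b$ is bounded below $\mu$ on an unbounded set
$S_b\subseteq S$, and $g_b\rst S_b$ determines $b$. As $\mu$ is a strong limit,
there are only $\mu$ such restrictions. This is a contradiction.

It remains to show that every $\nu\in C$ satisfying (\ref{e.many}) belongs to
$Y$. Fix such a $\nu$, and let
\[
Z=\{f(a)\mid f\in Y\mbox{ is a function and }a\in\dom(f)\cap\nu\}.
\]
By the usual argument with Skolem functions and G\"odel pairing, $Z\prec H$ and
$Y\cup\nu\subseteq Z$. Moreover $\nu\in\rng(m)\subseteq Z$. So by (\ref{e.many}),
$Z$ contains $\nu^+$ subsets of $\nu$. Since $2^\nu=\nu^+$, there is in $Z$ a
bijection between $\nu^+$ and $H_{\nu^+}^{\M}$. Hence $Z\cap\nu^+$ is unbounded
in $\nu^+$. It is also transitive, as $\nu+1\subseteq Z$. It follows that
\begin{equation}\label{e.z}
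H_{\nu^+}^{\M}\subseteq Z.
\end{equation}

Suppose that $\nu\notin Y$, and let $\nu^*$ be the least ordinal in $Y$ above
$\nu$. Then $\nu^*\ge\nu^+$, since otherwise $\nu=|\nu^*|\in Y$. We will code
each function $B:\nu^+\to2$ in $\M$ by an element of $H_{\nu^+}$.

Fix $B$. By (\ref{e.z}), for each $\gamma<\nu^+$ there are $f_\gamma\in Y$ and
$a_\gamma<\nu$ with $B\rst\gamma=f_\gamma(a_\gamma)$. Choose $a$ such that
$I=\{\gamma\mid a_\gamma=a\}$ is unbounded in $\nu^+$, and choose
$\rho\in Y\cap\nu$ above $a$. Since $\rho,\nu^*\in Y$, we may assume that
$f_\gamma:\rho\to{}^{<\nu^*}2$ for all $\gamma\in I$. If $u\in Y\cap\rho$, then
the length of $f_\gamma(u)$ lies in $Y\cap\nu^*$. Hence
\begin{equation}\label{e.short}
f_\gamma(u)\in{}^{<\nu}2\mbox{ for all }\gamma\in I\mbox{ and }u\in Y\cap\rho.
\end{equation}
For $\gamma<\gamma'$ in $I$ let
\[
A_{\gamma,\gamma'}=\{u<\rho\mid f_\gamma(u)\subseteq f_{\gamma'}(u)\}.
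\]
This set belongs to $Y$ and contains $a$. There is a strongly compact cardinal in
$(\rho,\nu)$, so there is a $(2^{|\rho|})^+$-complete ultrafilter $U$ on $I$ that
contains no bounded set. For each $\gamma\in I$ there is then a set $A_\gamma$
such that $A_{\gamma,\gamma'}=A_\gamma$ for $U$-almost all $\gamma'$. Choose $A$
such that $J=\{\gamma\in I\mid A_\gamma=A\}$ is unbounded. Then $a\in A\in Y$.

If $u\in A$, any two of the sequences $f_\gamma(u)$ with $\gamma\in J$ have a
common extension $f_{\gamma'}(u)$. So
\[
b_u=\bigcup_{\gamma\in J}f_\gamma(u)
\]
is a binary sequence. By (\ref{e.short}), it has length at most $\nu$ when
$u\in Y$. The code of $B$ is
\[
\big(a,\ A,\ \langle b_u\mid u\in A\cap Y\rangle\big)\in H_{\nu^+}.
\]

Suppose that $B'$ has the same code, obtained from functions $f'_\gamma$ and a
set $J'$. Let $\gamma\in J$ and $\gamma'\in J'$. For every $u\in A\cap Y$, the
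sequences $f_\gamma(u)$ and $f'_{\gamma'}(u)$ are initial segments of $b_u$, so
they are compatible. Since $A,f_\gamma,f'_{\gamma'}\in Y\prec H$, the same is
true for every $u\in A$. Taking $u=a$, we see that $B\rst\gamma$ and
$B'\rst\gamma'$ are compatible. As $J$ and $J'$ are unbounded, $B=B'$.

Thus $\M$ contains at most $2^\nu=\nu^+$ functions from $\nu^+$ to $2$. But it
contains at least $(\nu^{++})^{\M}=\nu^{++}$ of them. This contradiction shows
that $\nu\in Y$.
\end{proof}

We can now prove Theorem~\ref{main}(a). Let $\kappa$ be strongly compact, let
$\lambda\ge\kappa$ be a cardinal, and let $\Lambda$ be as in Lemma~\ref{code}.
Let $\mu$ be the supremum of the first $\Lambda^+$ strongly compact cardinals
above $\Lambda^+$. By Lemma~\ref{sc}(b), there is an unbounded covered
$A\subseteq\mu^+$. Let $H$ be as in Lemma~\ref{key}, and let $Y$ be the closure
of $A\cup\{\mu\}$ under a countable family of Skolem functions for $H$ that
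belongs to $\M$. Then $Y$ is covered. By Lemma~\ref{key} it contains a club
subset of $\mu$. Since $\cof(\mu)=\Lambda^+$, this club satisfies the hypothesis
of Lemma~\ref{code}. So $\lambda$ is covered.

As $\lambda$ was arbitrary, every ordinal is covered. By Lemma~\ref{sc}(a), we
may apply Lemma~\ref{silver} with $\rho=\kappa$, and so $\M$ has the
$\kappa$-cover property. \qed

\subsection{Proof of Theorem \ref{main}(b)}

Let $\kappa=\omega_1$. By Lemma~\ref{mm}, it is enough to prove the statement
about $\PFA$. Let $\lambda\ge\chi$ be a cardinal, and let $\Lambda$ be as in
Lemma~\ref{code}. By Lemma~\ref{pfa}, there is an unbounded covered
$A_0\subseteq\Lambda^+$. Let $A_1$ be the set of limit points of $A_0$ of
cofinality greater than $\lambda$.

We claim that $A_1$ is covered. Let $x\subseteq A_1$ be countable, and take a set
of ordinals $b\in\M$ with $x\subseteq b$ and $|b|<\chi$. For $\alpha\in x$, the
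set $b\cap\alpha$ is bounded in $\alpha$. So there is
$\beta_\alpha\in A_0\cap\alpha$ with $\alpha=\min(b\setminus\beta_\alpha)$. Thus
$x$ is the image of a countable subset of $A_0$ under a function in $\M$, which
proves the claim.

By Lemma~\ref{code} applied to $A_0\cup A_1$, the cardinal $\lambda$ is covered.
Hence $\M$ has the $\omega_1$-cover property. In particular, ordinals of
cofinality $\omega$ have cofinality $\omega$ in $\M$. Lemma~\ref{silver} now
applies with $\rho=\omega_2$. \qed

\subsection{From covering to correctness}

The following theorem completes the proof of Corollary~\ref{cor:mice}.

\begin{theorem}\label{sigma13}
Let $\delta$ be measurable, and let $\kappa<\delta$ be uncountable and regular.
Suppose that the cardinal correct inner model $\M$ has the $\rho$-cover property
for every regular $\rho\in[\kappa,\delta^+]$. Then $\M$ is $\Sigma^1_3$-correct.
\end{theorem}

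\begin{proof}
Let $U$ be a normal measure on $\delta$, with ultrapower embedding $j$, and let
$X=\M\cap V_\delta$. ``Almost all'' refers to $U$ and its powers $U^n$. Recall
that each set in $U^n$ contains $[I]^n$ for some $I\in U$.

We first show that each $h:[\delta]^n\to\On$ can be written, for almost all
$\vec\gamma$, as
\begin{equation}\label{e.rep}
h(\gamma_0,\dots,\gamma_{n-1})=F(b_0(\gamma_0),\dots,b_{n-1}(\gamma_{n-1})),
\end{equation}
with $F\in\M$ and $b_i:\delta\to X$ in $\V$. This is trivial for $n=0$. Let
$n>0$. By the $\delta^+$-cover property we may assume that $h$ maps into
$\delta$. For each cardinal $\gamma\in[\kappa,\delta)$, take a function
$b_{n-1}(\gamma):\gamma\to\delta$ in $\M$ whose range contains $h(\vec\xi,\gamma)$
for all $\vec\xi\in[\gamma]^{n-1}$. By normality, for each $\vec\xi$ there is an
ordinal $h'(\vec\xi)$ with $h(\vec\xi,\gamma)=b_{n-1}(\gamma)(h'(\vec\xi))$ for
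almost all $\gamma$. Now apply the induction hypothesis to $h'$.

Let $P$ be a set of reals that is $\Pi^1_2$ in a real of $\M$, and let $y\in P$.
By Shoenfield absoluteness, it suffices to show that $P\cap\M\neq\varnothing$.
Let $T\in\M$ be the Shoenfield tree on $\omega\times\delta$ for the complement of
$P$. Whether $(s,t)\in T$ depends only on $s$ and on the relative order of the
entries of $t$. So for any real $z$ and any uncountable $I\subseteq\delta$, we
have $z\in P$ if and only if $T_z\cap{}^{<\omega}I$ is well-founded.

Call $q\in{}^{<\omega}\omega$ a {\em pattern} if its range is an integer $n_q$.
Each finite sequence from $\delta$ has the form
$q(\vec\gamma)=\langle\gamma_{q(i)}\mid i<|q|\rangle$ for a unique pattern $q$
and a unique $\vec\gamma\in[\delta]^{n_q}$. For nonempty $q$, deleting the last
entry of $q(\vec\gamma)$ gives $q^*(\vec\gamma\rst e_q)$, where the pattern $q^*$
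and the set $e_q\subseteq n_q$ depend only on $q$. Let $h_q(\vec\gamma)$ be the
rank of $q(\vec\gamma)$ in $T_y$, or $0$ if $q(\vec\gamma)\notin T_y$.

Represent each $h_q$ as in (\ref{e.rep}). For $\gamma<\delta$, let
$B(\gamma)\in X$ be a $\kappa$-sequence whose range contains $b(\gamma)$ for each
of the countably many functions $b$ involved. Each $b(\gamma)$ occurs at a fixed
position in $B(\gamma)$ for almost all $\gamma$. So we may assume that all the
functions $b$ equal $B$. Covering the countably many functions $F$, we obtain a
sequence $\langle F_\alpha\mid\alpha<\kappa\rangle\in\M$ of functions from
${}^{<\omega}X$ to $\On$ such that each $h_q$ agrees almost everywhere with some
$\vec\gamma\mapsto F_\alpha(B(\vec\gamma))$. Here $B$ acts coordinatewise. Let
$\Phi$ be the set of $(\alpha,\beta,n,e)$ with $e\subseteq n$ such that
\[
F_\alpha(B(\vec\gamma))<F_\beta(B(\vec\gamma\rst e))\mbox{ for almost all }
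\vec\gamma\in[\delta]^n.
\]

We claim that $\Phi\in\M$. Let $R\in\M$ be the set of sequences
$\langle(\alpha,\beta,n,e)\rangle^\frown\vec x$ with $\vec x\in{}^nX$,
$e\subseteq n$ and $F_\alpha(\vec x)<F_\beta(\vec x\rst e)$. For
$Z\subseteq{}^{<\omega}X$ put
\[
\partial Z=\{s\in{}^{<\omega}X\mid s^\frown\langle j(B)(\delta)\rangle\in j(Z)\}.
\]
Then $(\alpha,\beta,n,e)\in\Phi$ if and only if
$\langle(\alpha,\beta,n,e)\rangle\in\partial^nR$. Let $\M_1=j(\M)$ and
$\M_2=j(\M_1)$. The models $\M$ and $\M_1$ agree below rank $\delta$, so $\M_1$
and $\M_2$ agree below rank $j(\delta)$. In particular $X$ and $j(B)(\delta)$
belong to $\M_2$. If $Z\in\M_1$, then $j(Z)\in\M_2$, so $\partial Z\in\M_2$, and
so $\partial Z\in\M_1$. Since $R=j(R)\cap{}^{<\omega}X\in\M_1$, all the sets
$\partial^nR$ are in $\M_1$.

The ultrapower is closed under countable sequences, and there $\M_1$ has the
$\kappa$-cover property. So all the $\partial^nR$ occur in a sequence
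$\langle Z_\alpha\mid\alpha<\kappa\rangle\in\M_1$ of subsets of ${}^{<\omega}X$.
Its image under $j$ is $\langle j(Z_\alpha)\mid\alpha<\kappa\rangle\in\M_2$. From
this, $\M_2$ computes the restriction of $\partial$ to
$\{Z_\alpha\mid\alpha<\kappa\}$, and hence the sequence
$\langle\partial^nR\mid n<\omega\rangle$. Thus
$\Phi\in\M_2\cap V_\delta\subseteq\M$, as claimed.

Consider the tree of attempts to build a real $z$ and a map
$q\mapsto\alpha(q)<\kappa$ such that
\[
(\alpha(q),\alpha(q^*),n_q,e_q)\in\Phi\mbox{ for every nonempty pattern }
q\in T_z.
\]
This tree belongs to $\M$, and $y$ provides a branch in $\V$. So it has a branch
$(z,\alpha)$ in $\M$. Choose $I\in U$ on which the countably many inequalities
asserted by this branch all hold. Then
$q(\vec\gamma)\mapsto F_{\alpha(q)}(B(\vec\gamma))$ decreases along
$T_z\cap{}^{<\omega}I$. Hence $z\in P\cap\M$.
\end{proof}

\section{Discussion}\label{sect:dis}

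\subsection{Removing the large cardinals}

By Theorem~\ref{main}(b), a counterexample to Conjecture~\ref{conj} would have to
fail the $\chi$-cover property for every uncountable $\chi$. So the full
conjecture would follow from a positive answer to the next question.

\begin{question}
Assume $\MM$. Must every cardinal correct inner model have the $\chi$-cover
property for some uncountable $\chi$?
\end{question}

Our proof of Lemma~\ref{key} needs the ultrafilter $U$ to make the functions
$f_\gamma$ cohere on a single set $A$. We do not know how to obtain this from a
forcing axiom.

One should not expect a local argument. Suppose that $j:\V\to\mathbf N$ is a
nontrivial elementary embedding, that $\lambda$ is its first fixed point above
the critical point, and that $V_\lambda\subseteq\mathbf N$. Then $\mathbf N$ has
the same theory as $\V$, so it satisfies $\MM$ if $\V$ does. It also has the same
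cardinals up to $\lambda^{+\omega}$. Yet $j[\lambda]\notin\mathbf N$ by Kunen
\cite{Ku}, and $j[\lambda]$ is a countable union of members of $V_\lambda$. So
$\mathbf N$ omits an $\omega$-sequence from $\lambda$.

\subsection{The case of $\PFA$}

The hypothesis on ordinals of cofinality $\omega_1$ in
Corollary~\ref{cor:cv}(b) is necessary for the conclusion. We do not know whether
it is redundant, that is, whether $\PFA$ suffices for Lemma~\ref{mm}.

\subsection{Stronger mice}

The proof of Theorem~\ref{sigma13} works because the measures needed for a
$\Pi^1_2$ set are the powers of one measure, so that $\Phi$ is computed by
iterating the single operation $\partial$. We have no substitute for this at the
higher projective levels.

\begin{question}
Under the hypotheses of Corollary~\ref{cor:mice}, is $\M$ projectively correct?
Does it contain every sound, fully iterable mouse that projects to $\omega$?
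\end{question}

\end{document}
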